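# A Constant-Factor Approximation for Uniform Capacitated k-Median

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time constant-factor approximation algorithm for metric $k$-median with uniform hard capacities. It opens at most $k$ facilities and violates no capacity. The best previous ratio was $O(\log k)$. The result extends to opening costs, and hence to facility location in which every open facility must serve exactly $U$ clients.

## 1. Introduction

An instance of *uniform capacitated $k$-median* consists of $n$ clients and a set of facilities in a metric space, together with integers $k$ and $U$. We must open at most $k$ facilities and assign each client to one of them, with at most $U$ clients per facility. The objective is the total assignment distance.

**Previous work.** Whether a constant approximation exists has been open since the work of Charikar, Guha, Tardos and Shmoys [8], who obtained one by violating capacities by a factor of 3. The best polynomial-time ratio without violations is $O(\log k)$, by tree embedding [2]. This holds even if several facilities may be opened at one location; see [9, 11, 19] for the status in late 2026. Constant ratios are known in three relaxed settings:

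- with $(1+\varepsilon)k$ facilities, first by Li [17], and now with ratio about $7+2\ln(1/\varepsilon)$ [9];
- with capacities $(1+\varepsilon)U$ [7, 12, 11];
- in time exponential in $k$ [2, 10].

For facility location with both lower and upper bounds on the loads, the known constant approximations violate at least one bound [13, 15].

**Theorem 1.** *There is a deterministic polynomial-time $O(1)$-approximation algorithm for uniform capacitated $k$-median. It opens at most $k$ distinct facilities and assigns at most $U$ clients to each.*

**Corollary 2.** *The same holds when arbitrary nonnegative opening costs are added to the objective. In particular, facility location in which each open facility must serve exactly $U$ clients has an $O(1)$-approximation.*

The constant is very large, and we do not optimize it. Non-uniform capacities remain open.

**Method.** Give each client mass $1/U$. Up to constant factors, only the demand vector modulo 1 matters. The algorithm has three steps.

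1. We move demand, at cost $O(\mathrm{OPT})$, until its fractional part has constant mass in every ball of a suitable radius $R$ (Section 4). This is the main step. It rests on a local-to-global principle (Section 3): a vector that is cheap to transport inside every ball is nearly the cheapest in its class modulo 1.
2. We solve the resulting sparse instance using $O(\mathrm{OPT}/R)$ extra facilities (Section 5). The tool is a $k$-median version of the capacity-discounted facility location problem, which Ahmadian and Swamy [3] introduced for lower-bounded facility location.
3. We delete the extra facilities greedily. The radius $R$ is chosen so that this costs $O(\mathrm{OPT})$ (Section 6).

Step 1 borrows ideas from moat growing [14], Lipschitz truncation [1], and the round-or-cut method as used in [4, 17].

Throughout, "compute" means in deterministic polynomial time. "Guess" means trying polynomially many values and keeping the best feasible final solution.

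## 2. Plans and basic tools

Let $(V,d)$ be a finite metric space with closed balls $B(p,r)$. For $a\in\mathbb R^V$, write $a(S)=\sum_{v\in S}a_v$, and define $a^+$, $a^-$ and $|a|$ coordinatewise. Write $a\equiv a'$ if $a-a'$ is integral.

If $a(V)=0$, let $\|a\|$ be the minimum cost of transporting $a^+$ to $a^-$. In an unweighted graph, $\|a\|=\min\{|f|:\partial f=a\}$. Here $f$ is a flow, $\partial f$ is its vector of net outflows, and $|f|=\sum_e|f_e|$.

A **plan** for $y\in\mathbb R^V$ is a pair $(\nu,\ell)$ with $\nu\in\mathbb Z^V$, $\ell\le\nu$ and $\ell(V)=y(V)$. Think of $\nu$ as facility counts and $\ell$ as loads; negative entries are allowed. The plan has

- **cost** $\|y-\ell\|$ and **size** $\nu(V)$;
- **slack** $\omega=\nu-\ell\ge0$ and **waste** $\omega(V)$.

Suppose $y'=y-a-\Delta$ with $a(V)=0$ and $\Delta$ integral. Subtracting $\Delta$ from $\nu$ and $\ell$ *transfers* plans between $y$ and $y'$. This preserves waste and changes cost by at most $\|a\|$.

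For $y\ge0$ and $N\in\mathbb Z_{\ge0}^V$, let $c_y(N)$ be the minimum cost of fractionally assigning $y$ to the multiset $N$ of unit-capacity facilities. Such an assignment gives a plan of no greater cost. Conversely, a plan with $\nu\ge0$ costs at least $c_y(\nu)$, because it transports $y+\omega$ to $\nu$.

**Lemma 3.** *Given a plan of cost $c$, one can compute a plan of the same size, of cost at most $2c$, with $\nu^-(V)\le\lceil y^-(V)\rceil$. In particular, $\nu\ge0$ if $y\ge0$.*

*Proof.* We can transport $y^++\omega+\nu^-$ to $y^-+\nu^+$ at cost $c$. At least $\nu^-(V)-y^-(V)$ units go from $\nu^-$ to $\nu^+$. By flow integrality, some matching of cost at most $c$ matches all but at most $\lceil y^-(V)\rceil$ negative units to positive units. Cancel the matched units and keep $\omega$ unchanged. ∎

The next two lemmas are essentially known; see [5] and [17, Theorem 1.2].

**Lemma 4.** *For $y\ge0$ and feasible multisets $N,\nu$, one can compute $N'\le N$ with $N'(V)\le\nu(V)$ and $c_y(N')\le c_y(N)+2c_y(\nu)$.*

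*Proof.* The loads of the facilities of $\nu$ can be sent to those of $N$ at cost at most $c_y(\nu)+c_y(N)$. A basic optimal transport is a forest in which each tree uses at most one facility of $N$ that is not full. Each tree therefore uses no more facilities of $N$ than of $\nu$. Let $N'$ consist of the facilities used, and route $y$ through $\nu$. ∎

**Lemma 5.** *Suppose $y$ has a plan of waste $W$ and cost $c^*$. Given a plan of waste $W+j$ and cost $c$, and an integer $0\le m\le j$, one can compute a plan of waste $W+m$ and cost at most $2c+4c^*j/(m+1)$.*

*Proof.* Shift $y$ by an integral vector so that $y\ge0$, and apply Lemma 3 to both plans. Then repeatedly delete the facility whose deletion is cheapest.

Suppose the current multiset $N$ has waste $W+i$. By Lemma 4, some $N'\le N$ omits at least $i$ facilities and has $c_y(N')\le c_y(N)+4c^*$. View the two optimal assignments as flows into a common sink, and decompose their difference into conformal simple cycles. Each cycle has nonnegative cost and unloads at most one facility. Applying the cycles that unload an omitted facility empties it. So some single deletion costs at most $4c^*/i$. Sum over $m<i\le j$. ∎

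For $b\in\mathbb R^V$ and $F\subseteq V$, let $\kappa_b(F)$ be the minimum cost of serving the demand $b^+$ when each $v$ has free capacity $b_v^-$ and the points of $F$ have unlimited capacity. This is the capacity-discounted model of [3]. Transporting $b^++\ell^-$ to $b^-+\ell^+$ shows that

$$\kappa_b(F)\le\|b-\ell\|\quad\text{if }\ell(V)=b(V)\text{ and }\ell\le0\text{ outside }F.\tag{1}$$

**Lemma 6.** *Given $b$, closing costs $\gamma\in\mathbb R^V_{\ge0}$ and $0\le q\le|V|$, one can compute a 6-approximate minimizer of $\kappa_b(F)+\gamma(V\setminus F)$ subject to $|F|=q$.*

*Proof.* We combine the path analysis of [3] with the swaps of [6, 16]. Assume $q\ge1$. Perform single swaps as long as they reduce the objective by more than a $1/(6q)$ fraction. Let $F$ be the result, $\Gamma$ its value, and $F^*$ an optimum.

For the analysis, split demands and free capacities into equal atoms. Give each atom served by a facility its own copy of that facility. The optimal assignments for $F$ and $F^*$ then form alternating cycles and paths. Let $a_P$ and $a_P^*$ be their costs on a component $P$.

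Orient each path so that it starts with an $F$-edge. It ends at a facility of $F^*$ or at currently unused capacity. Unless $P$ ends in $F^*\setminus F$, switching it to its $F^*$-edges is feasible for $F$, so $a_P\le a_P^*$.

Map each $o\in F^*$ to a nearest point $\mathrm{near}(o)\in F$. If $i\in F\setminus F^*$ has exactly one preimage, pair it with that preimage. At least half of the remaining $i\in F\setminus F^*$ have no preimage. Pair the remaining $o\in F^*\setminus F$ with these, using each at most twice.

For a pair $(i,o)$, close $i$, open $o$, and switch all paths that end at $o$ or start at $i$. If a path from $i$ ends at a facility $o'\ne o$, forward its last atom to $\mathrm{near}(o')\ne i$. This costs at most $d(o',i)\le a_P+a_P^*$ per unit path. Thus each switched path not ending at $o$ adds at most $2a_P^*$.

Summing over the at most $q$ pairs, and adding $0\le a_P^*-a_P$ for the components not ending in $F^*\setminus F$, gives
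$$-\Gamma/6\le5\kappa_b(F^*)-\kappa_b(F)+2\gamma(F\setminus F^*)-\gamma(F^*\setminus F).$$
Hence $5\Gamma/6$ is at most five times the optimum. ∎

**Lemma 7.** *Let $K\ge1$ and $j$ be integers with $|y|(V)\le K$ and $j\ge y(V)$. One can compute an $O(K)$-approximately cheapest plan of size $j$.*

*Proof.* Let $c$ be the optimal cost. By Lemma 3, some plan of cost at most $2c$ has $\nu^+(V)\le j+K$. By (1) and Lemma 6, we find $F$ with $|F|\le j+K$ and $\kappa_y(F)\le12c$. Rounding up the load at each point of $F$ gives a plan of size at most $j+2K$. Pad it, or apply Lemma 5 with $m=0$. ∎

## 3. Light vectors are nearly optimal

For a 1-Lipschitz function $\tau\ge0$, define

$$\begin{aligned}
\|a\|_\tau&=\max_{|\phi|\le\tau}\langle\phi,a\rangle=\min_h\big(\|a-h\|+\langle\tau,|h|\rangle\big),\\
\|a\|_\tau^+&=\max_{0\le\phi\le\tau}\langle\phi,a\rangle=\min_h\big(\|a-h\|+\langle\tau,h^+\rangle\big).
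\end{aligned}\tag{2}$$

Here $\phi$ ranges over 1-Lipschitz functions, and $h(V)=a(V)$. The equalities are minimum-cost flow duality. If $a$ is integral, then $h$ and the transport can be chosen integral. Clearly $\|a\|^+_\tau\le\|a\|_\tau\le\|a\|_\tau^++\|-a\|_\tau^+$.

Fix $\eta=10^{-3}$. The **tent** of radius $r>0$ at $p$ is $T_{p,r}=(r-d(p,\cdot))^+$. It is **light** for $b$ if $\|b\|_{T_{p,r}}\le\eta r$, and **heavy** otherwise. The vector $b$ is **$\tau$-light** if every tent with $r\le\tau(p)$ is light.

**Lemma 8.** *If $b$ is $\tau$-light and $\Delta$ is integral, then $\|\Delta\|^+_\tau\le40\|\Delta-b\|^+_\tau$. Consequently, both $\|\Delta\|_\tau$ and $\|b\|_\tau$ are at most $81\|\Delta-b\|_\tau$.*

*Proof.* Let $M=\|\Delta\|_\tau^+$, attained by $\phi$. We replace $\phi$ by a function that lies under light tents of total radius $O(M)$.

By (2), $\Delta$ is a sum of *pairs* $1_u-1_v$ and *singles* $1_u$, minus a nonnegative vector. Pairs cost $d(u,v)$, singles cost $\tau(u)$, and the total cost is $M$. Replace each pair with $d(u,v)>\min(\tau(u),\tau(v))/20$ by the single $u$. Give each remaining pair weight $d(u,v)$ and each single weight $\tau(u)/20$. These *items* have total weight at most $2M$. An item containing $u$ has weight at most $\tau(u)/20$.

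Let $d'$ be the shortest-path distance when travel across pairs is free. Let $\phi'$ equal $0$ at singles and $\phi$ elsewhere. Put
$$\theta(p)=\min_q\big(21d'(p,q)+\phi'(q)\big),\qquad g=\phi-\theta.$$
Then $0\le\theta\le\phi$. Also, $\theta$ vanishes at singles and agrees on the two ends of each pair. So $\langle\theta,\Delta\rangle\le0$, and $\langle g,\Delta\rangle\ge M$.

Suppose $g(p)>0$, and take a simple path attaining $\theta(p)$. Let $\lambda$ be its paid length. List the pairs it crosses, followed by the single at its end if there is one. Let $w$ be their total weight. Since $\phi$ is 1-Lipschitz and $\phi\le\tau$,
$$0<g(p)\le20(w-\lambda),\qquad g(p)\le\tau(p),\qquad\lambda\le\tau(p)/21.$$

Let $I(p)$ be the shortest prefix of the list with weight above $\tau(p)/20$, or the whole list if there is none. Let $w_p$ be its weight. In both cases $g(p)\le20w_p$ and $\lambda\le w_p$, so $I(p)$ lies within distance $2w_p$ of $p$. Its last item is reached within distance $\tau(p)/10$, so that item weighs at most $1.1\tau(p)/20$. Thus $5w_p\le\tau(p)$.

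Scan these points by decreasing $w_p$, and select $p$ if $I(p)$ shares no item with those already selected. For the selected points $p_1,p_2,\dots$, the tents $T_i=T_{p_i,5w_{p_i}}$ are light and have total radius at most $10M$.

Every $p$ with $g(p)>0$ has a selected $p_i$ with $w_{p_i}\ge w_p$ and $d(p,p_i)\le4w_{p_i}$. Therefore the 1-Lipschitz function $\psi=g/22$ satisfies $0\le\psi\le\max_iT_i$.

Let $\psi_0=0$ and $\psi_i=\min(\psi,\max_{j\le i}T_j)$. Each $(\psi_i-\psi_{i-1})/2$ is 1-Lipschitz and lies between $0$ and $T_i$. Hence $|\langle\psi,b\rangle|\le20\eta M$, and
$$\|\Delta-b\|_\tau^+\ge\langle\psi,\Delta-b\rangle\ge M/22-M/50\ge M/40.$$
For the consequence, apply this also to $-b$ and $-\Delta$. ∎

## 4. Sparsification

From now on, $d$ is the metric of a connected unweighted graph $G=(V,E)$. A vector $a$ is **$(K,R)$-sparse** if $|a|(B(p,R))\le K$ for all $p$.

**Theorem 9.** *Let $y$, $L\ge|\operatorname{supp}y|$ and $R\ge1024$ be given. Suppose $y\equiv\partial f^*-\omega$ for some unknown flow with $|f^*|\le L$ and some unknown $(1,R)$-sparse $\omega\ge0$. Then one can compute a flow $f$ with $|f|=O(L)$ and an $(O(1),R/2)$-sparse vector $y'\equiv y-\partial f$.*

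We describe a process that takes a $(2,R)$-sparse vector $\bar\omega\ge0$ as an estimate of $\omega$. It either succeeds or yields an inequality separating $\bar\omega$ from $\omega$. It uses a constant $\varepsilon>0$, fixed in Section 4.3. The constants in Section 4.2 do not depend on $\varepsilon$.

### 4.1 The process

We maintain the following objects.

- A partition of $V$ into *classes*. Let $\delta$ be the distance in $G$ when moves inside a class are free. Tents and the norms (2) refer to $\delta$. In other words, they are taken in the quotient graph, with vectors summed over classes.
- A vector $b\equiv y$.
- A set $H$ of *bought* edges. Let $D$ be the distance in $G$ when bought edges are free. Modulo 1, a bought edge can carry any flow at cost at most $1/2$.
- A set $A$ of *hubs*, and a set $Z$ of *anchors*. Each anchor $z$ carries a number $s_z\ge0$.
- A scale $s$.

Hubs mark places where the right integer has not yet been determined. Anchors mark places that we leave unresolved because slack may be nearby.

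Initially the classes are singletons, $b=y$, $A=\operatorname{supp}y$, $H=Z=\emptyset$ and $s=1$. Let $\rho_*$ be the largest power of 8 not exceeding $R/1024$. While $s<\rho_*$, run the following **stage** with $\rho=8s$.

**Step 0 (shortcuts).** Buy edges, as described in Lemma 11, until
$$\delta(p,q)\le16\rho\ \Longrightarrow\ D(p,q)\le32\rho.\tag{3}$$
To *link* such a pair means to buy a $D$-shortest path between them.

**Step 1 (primary anchors).** While some $p$ has $\delta(p,Z)>16\rho$ and $\bar\omega(B_\delta(p,8\rho))\ge\varepsilon$, add $p$ to $Z$ with $s_p=s$. Call this ball its *witness*.

**Step 2 (secondary anchors).** While some hub $p$ is within $\delta$-distance $16\rho$ of an anchor, link the two and move $p$ from $A$ to $Z$, with $s_p=0$.

**Step 3 (seeds).** The *centers* are the hubs and the seeds chosen so far in this stage. While some heavy tent $T_{p,r}$ has $r\le\rho$, $\delta(p,Z)>16\rho$, and $p$ farther than $3\rho$ from all centers, make $p$ a *seed*.

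**Step 4 (groups).** Call two centers adjacent if their $\delta$-distance is at most $16\rho$. The connected components are the *groups*. Link each group $Q$ along a spanning tree, and choose a root $z_Q\in Q$. Define
$$\Omega_Q=B_\delta(Q,8\rho),\qquad\sigma_Q=\min\{\delta(\cdot,A),\ (8\rho-\delta(\cdot,Q))^+\}.$$
The regions $\Omega_Q$ are disjoint, and they are farther than $8\rho$ from all anchors.

**Step 5 (contraction).** Call $Q$ *quiet* if both of the following hold.

- (a) $\|b\|_{\sigma_Q}\le\eta s$.
- (b) There are integers $t\in[3\rho,4\rho]$ and $j$ such that, after merging $B_\delta(Q,t)$ into one class and adding $j$ to $b$ at $z_Q$, we have $\|b\|_{T_{z_Q,r}}\le\eta r/2$ for all $r\le2\rho$.

Other groups are *loud*. Simultaneously make the change in (b) for each quiet group, and merge $B_\delta(Q,t)$ with $t=3\rho$ for each loud group. The new hubs are the roots of the loud groups. Set $s=\rho$.

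The process runs in polynomial time. For fixed $p$ and $\lfloor r\rfloor$, a tent is linear in $r$, so each test is a linear program. In (b), the case $r=1$ determines $j$ from $t$.

### 4.2 Analysis

**Lemma 10.** *Before and after every stage, $b$ is $\tau$-light, where*
$$\tau(p)=\min\Big\{s,\ \delta(p,A),\ \min_{z\in Z}\max\big(s_z,\delta(p,z)/128\big)\Big\}.$$

*Proof.* Initially, all relevant tents vanish on $\operatorname{supp}y$. Use primes for the state after a stage, and consider a tent $T'_{p,r}$ with $r\le\tau'(p)$. It vanishes on the classes of the loud groups.

If it is positive on the class of a quiet group $Q$, it lies below $T'_{z_Q,2r}$ and is light by (b). The changes made for other groups do not reach that tent.

Otherwise it vanishes on all new classes. It then equals the old tent $T_{p,r}$, the vector $b$ is unchanged on its support, and merging has only removed test functions. There are two cases.

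- If $r\le s$, then $r\le\tau(p)$, because every old hub either lies in a new class or has become a secondary anchor. So the tent is light by induction.
- If $r>s$, then $\delta(p,Z)\ge128r>16\rho$. Also, $p$ lies outside the new classes, so it is farther than $3\rho$ from all centers. The tent is light because Step 3 terminated. ∎

Define
$$\Sigma=\rho_*|A_{\rm final}|+\sum_{\text{stages}}\rho\cdot\#\{\text{hubs at the start of the stage, and seeds}\},\qquad\beta=\sum_Q\rho_Q1_{\Omega_Q}.$$
The last sum is over the groups of all stages, and $\rho_Q$ is the value of $\rho$ in the stage of $Q$. Since Step 1 terminated, $\bar\omega(\Omega_Q)\le\varepsilon|Q|$. Hence
$$\langle\beta,\bar\omega\rangle\le\varepsilon\Sigma.\tag{4}$$

**Lemma 11.** *Step 0 can be implemented so that the final $H$ satisfies $|H|=O(\Sigma)$.*

*Proof.* Give the class created for $Q$ weight $32\rho_Q$. By (3) and the linking, this bounds the $D$-distance from its vertices to $z_Q$. Give each component of $(V,H)$ the largest weight of a class ever created with its root in that component, or zero if there is none. Let $\Psi$ be the sum of the component weights. Buying edges never increases $\Psi$, and creating classes increases it by at most $32\Sigma$ in total.

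Suppose $p,q$ violate (3), and take a $\delta$-shortest path between them. Label each nonsingleton class on it by the component containing its root. Moving from $p$, skip from the first occurrence of each label to its last by travelling through that component.

This gives a $p$–$q$ walk through distinct components, of total weight $w$ say, whose $D$-length is at most $16\rho+2w$. Thus $w>8\rho$, whereas each component weighs at most $32s=4\rho$. Buy the walk. This adds at most $4w$ edges and reduces $\Psi$ by at least $w/2$.

So Step 0 buys $O(\Sigma)$ edges overall. The links add at most $32\Sigma$ more. ∎

**Lemma 12.** *Evaluate each norm $\|b\|_{\sigma_Q}$ in its own stage, before Step 5. Then*
$$\Sigma+\sum_Q\|b\|_{\sigma_Q}=O(L+\langle\beta,\omega\rangle).$$

*Proof.* Fix a group $Q$. Let $E_Q$ be the set of edges inside $\Omega_Q$ that join different classes, and put
$$\mu_Q=\sum_{e\in E_Q}|f_e^*|+8\rho\,\omega(\Omega_Q).$$
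The vector $\Delta=b-\partial f^*+\omega$ is integral, and $\|\Delta-b\|_{\sigma_Q}\le\mu_Q$.

Let $\tau$ be the function of Lemma 10 at the start of the stage. We have $\sigma_Q\le64s$, and all anchors are farther than $64s$ from $\Omega_Q$. So $\sigma_Q/128\le\tau$. Lemma 8, applied with $\sigma_Q/128$, gives
$$\|b\|_{\sigma_Q},\ \|\Delta\|_{\sigma_Q}=O(\mu_Q).\tag{5}$$

*Seeds.* A seed $p$ has $\tau(p)=s$, so its heavy tent has radius greater than $s$. The tents of the seeds in $Q$ lie below $\sigma_Q$ and have disjoint, nonadjacent supports. Adding their test functions shows that each seed contributes more than $\eta s$ to $\|b\|_{\sigma_Q}$. So quiet groups have no seeds, and a loud group has $O(\mu_Q/\rho)$ seeds.

*Loud groups have $\mu_Q=\Omega(\rho)$.* Suppose $\mu_Q\le c\rho$ for a sufficiently small absolute constant $c$. Then (a) follows from (5). We verify (b).

By (2), in the quotient graph we can write $\Delta=\partial g+h$, where $h$ is integral and
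$$|g|+\langle\sigma_Q,|h|\rangle=O(c\rho)<\rho.$$
On the annulus $\rho\le\delta(\cdot,Q)\le7\rho$ we have $\sigma_Q\ge\rho$, so $h$ vanishes there. Put $j=-h(B_\delta(Q,\rho))$.

Let $x_i$ be the sum of $|f_e^*|+|g_e|$ over the edges of $E_Q$ whose farther endpoint is at distance $i$ from $Q$. Then $\sum_ix_i\le\eta\rho/8$. Some integer $t\in[3\rho,4\rho]$ satisfies
$$x_{t+1}+\dots+x_{t+u}\le\eta u/8\quad\text{for all }u\ge1.$$
Otherwise we could concatenate violating intervals from $3\rho$ until passing $4\rho$, and their total would exceed $\eta\rho/8$.

Use this $t$ and $j$. A test function $\psi$ for the new tent $T_{z_Q,r}$, with $r\le2\rho$, is constant on $B_\delta(Q,t)$ and vanishes from distance $t+r$ onward. Hence $\langle\psi,h+j1_{z_Q}\rangle=0$, and
$$|\langle\psi,b+j1_{z_Q}\rangle|=|\langle\psi,\partial(f^*+g)-\omega\rangle|\le\min(1,r)\frac{\eta\lceil r\rceil}{8}+r\,\omega(\Omega_Q)\le\frac{\eta r}{2}.$$
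So $Q$ is quiet.

*Summation.* An edge belongs to $E_Q$ for at most two loud groups. To see this, consider the first such group and its hub. In the next stage there are two possibilities. If the hub is a center, the edge is absorbed into a class. If the hub becomes an anchor, all later regions avoid the edge. Therefore
$$\sum_{Q\text{ loud}}\mu_Q\le2L+8\langle\beta,\omega\rangle.$$

The initial hubs contribute at most $8L$ to $\Sigma$. Every other contribution comes from the seeds or the new hub of a loud group $Q$, and these total $O(\mu_Q)$. Finally, the norms of loud groups are bounded by (5), and those of quiet groups sum to at most $\Sigma$ by (a). ∎

The next lemma undoes all contractions at once. The Lipschitz constant in its proof stays fixed across stages, which is why the number of stages does not enter the bound.

**Lemma 13.** *In the final state, let $\pi=\min\{\rho_*,D(\cdot,A\cup Z)\}$. There is an absolute constant $C$ such that every $\phi$ that is 1-Lipschitz for $D$ and has $|\phi|\le\pi$ satisfies*
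$$\Sigma+\langle\phi,b\rangle\le C\big(L+\langle\beta+|\phi|,\omega\rangle\big).\tag{6}$$

*Proof.* Replay the process while maintaining a function $\theta$, initially equal to $\phi$, such that

- $\theta$ is 64-Lipschitz for $\delta$;
- $|\theta-\phi|\le32s$;
- $\theta=\phi$ on $A$.

Consider a group $Q$, with contraction radius $t$. Since $Q$ is linked, $\phi$ has a single value $c_Q$ on it. On $\Omega_Q$, (3) gives $|\phi-c_Q|\le32\rho$, and hence $|\theta-c_Q|\le64\rho$. Define $\theta'$ on $\Omega_Q$ by clipping $\theta(p)$ to the interval with endpoints
$$c_Q\pm64\,(\delta(p,Q)-t)^+.$$
Leave $\theta$ unchanged outside the regions.

Nothing changes at distance $5\rho$ or more from $Q$. Clipping is a median of three 64-Lipschitz functions, so it preserves the Lipschitz bound on every edge. It also makes $\theta'$ equal to $c_Q$ on the new class. Since $\theta'$ lies between $\theta$ and $c_Q$, we have $|\theta'-\phi|\le32\rho$. So all three properties persist.

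The function $(\theta-\theta')1_{\Omega_Q}$ is 128-Lipschitz for the old $\delta$. It vanishes on the old hubs, has magnitude at most $64\rho$, and is supported within $5\rho$ of $Q$. Its absolute value is therefore at most $128\sigma_Q$. Moreover, $b$ changes only at roots, where $\theta'=\phi$. Thus
$$\langle\phi-\theta',b'\rangle=\langle\phi-\theta,b\rangle+\langle\theta-\theta',b\rangle\le\langle\phi-\theta,b\rangle+128\sum_{Q\text{ in this stage}}\|b\|_{\sigma_Q}.$$
By Lemma 12, the final $\theta$ satisfies $\Sigma+\langle\phi-\theta,b\rangle=O(L+\langle\beta,\omega\rangle)$.

It remains to bound $\langle\theta,b\rangle$. We have $|\theta|\le33\rho_*$, and $\theta=0$ on the final hubs. For an anchor $z$ we have $|\theta(z)|\le32s_z$, because $\phi(z)=0$ and $\theta(z)$ never changes once $z$ is an anchor. Together with the Lipschitz bound, these facts give $|\theta|/10^4\le\tau$.

Apply Lemma 8 with the function $|\theta|/10^4$ and $\Delta=b-\partial f^*+\omega$. It yields
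$$\langle\theta,b\rangle=O(L+\langle|\theta|,\omega\rangle).$$
Finally, $\theta$ changes only inside regions, so $|\theta|\le|\phi|+32\beta$. This proves (6). ∎

### 4.3 Proof of Theorem 9

Set $\varepsilon=1/(2C)$. Run the ellipsoid method over the polytope of nonnegative $(2,R)$-sparse vectors. For a query $\bar\omega$ in the polytope, run the process and solve the linear program
$$M=\max_\phi\big(\langle\phi,b\rangle-C\langle|\phi|,\bar\omega\rangle\big)\ge0,$$
where $\phi$ ranges over the functions of Lemma 13.

Suppose (6) fails for the maximizer when $\omega$ is replaced by $\bar\omega$. Its coefficients $\beta+|\phi|$ are nonnegative, so it separates $\bar\omega$ from the entire box $\omega+[0,1/|V|]^V$. This box lies in the polytope. By the volume bound, after polynomially many queries we reach one for which (6) holds. For that query, (4) gives
$$\Sigma/2+M\le CL.$$

By duality, $M=\min\{\|b-e\|_\pi:|e|\le C\bar\omega\}$, with the norm taken for $D$. So we can compute a decomposition $b=e+\partial f+h$ in which the flow outside $H$, plus $\langle\pi,|h|\rangle$, totals $M$.

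Whenever $\pi(v)<\rho_*$, route $h_v$ to a $D$-nearest hub or anchor. Route the mass at secondary anchors along $H$ to primary anchors. Then reduce modulo 1 the flows on $H$ and the masses at hubs and primary anchors. Using Lemma 11, we obtain
$$y\equiv\partial f+e+h+h',\qquad|f|=O(L),\qquad|h|(V)=O(L/R),$$
where $|h'|\le1/2$ and $h'$ is supported on hubs and primary anchors. The vector $e$ is $(2C,R)$-sparse. There are at most $\Sigma/\rho_*=O(L/R)$ hubs.

We now count primary anchors, using balls in the original metric $d$. By Step 1, their witnesses are pairwise disjoint and each has $\bar\omega$-mass at least $\varepsilon$. Call an anchor $z$ *regular* if its witness lies in $B(z,R/2)$. Any ball of radius $R/2$ contains at most $2/\varepsilon$ regular anchors.

Let $q$ lie in the witness of an irregular anchor. Some other point of that witness is at $d$-distance more than $R/4$ from $q$. By (3), its $D$-distance from $q$ is at most $64\rho_*\le R/16$. Hence $B(q,R/4)$ contains at least $R/8$ bought edges.

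A maximal set of such points $q$ with pairwise distances above $R$ therefore has at most $8|H|/R$ members. Their $R$-balls cover all irregular witnesses. So there are at most $16|H|/(\varepsilon R)=O(L/R)$ irregular anchors.

Thus $e+h+h'=y_1+y_2$, where $y_1$ is $(O(1),R/2)$-sparse and $|y_2|(V)=O(L/R)$. While some ball of radius $R/2$ has $|y_2|$-mass $x>1$, move that part of $y_2$ to the center and reduce it modulo 1. This costs at most $xR/2$ and lowers $|y_2|(V)$ by at least $x/2$. The total extra cost is $O(L)$. At the end, $y'=y_1+y_2$ is $(O(1),R/2)$-sparse. ∎

## 5. Sparse instances

**Theorem 14.** *Fix an integer $K$. Suppose $y$ is $(K,R)$-sparse, with $R\ge8$, and has a plan of waste $W$ and cost at most $L$. Then one can compute a plan of cost $O(L)$ and waste at most $W+O(L/R)$. The constants depend only on $K$.*

*Proof.* Let $r=\lfloor R/4\rfloor$. Call $p$ *rich* if $|y|(B(p,r))>\eta$.

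**A comparison plan.** Let $\tau(p)$ be the minimum of $r$ and the distance from $p$ to the rich vertices. Then $-y$ is $\tau$-light. For the promised plan $(\nu,\ell)$, Lemma 8 gives
$$\|-\nu\|^+_\tau\le40\|y-\nu\|_\tau^+\le40\|y-\ell\|\le40L.$$
By (2), some integral $\nu'$ has $\|\nu-\nu'\|+\langle\tau,(\nu')^-\rangle\le40L$.

Replace $\nu$ by $\nu'$, and move each negative unit at a vertex with $\tau<r$ to a nearest rich vertex, keeping the slack fixed. Cancel each remaining negative unit at a non-rich vertex by adding a facility. This gives a plan $(\nu^*,\ell^*)$ of cost at most $41L$ and waste at most $W+40L/r$, with $\nu^*\ge0$ at all non-rich vertices. Let $f^*$ be an optimal flow for $y-\ell^*$.

**Clusters.** Take a maximal set of rich centers with pairwise distances above $2r$. For an integer $t\in[2r,3r)$, assign each vertex to the first center within distance $t$, if there is one. This gives clusters $S$ with centers $z_S$. The remaining *outside* vertices are not rich.

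The $r$-balls around the centers are disjoint, so at most $K/\eta$ centers lie within $3r$ of any vertex. An edge therefore leaves a cluster for at most $K/\eta$ values of $t$. Let $x_S$ be the sum of $|f^*_e|$ over edges leaving $S$. Guess a value of $t$ for which
$$\sum_Sx_S=O(L/r).\tag{7}$$

**Inner problems.** Let $n_S$ be an integer nearest to $y(S)$. For $j\ge n_S$, apply Lemma 7 on $S\cup\{z_S\}$, with size $j$, to
$$y^{S,j}=y|_S-(y(S)-j)^+1_{z_S}.$$
Let $h_S(j)$ be the cost of the resulting plan. Put $j_S^*=\max(n_S,\nu^*(S))$. We claim that
$$\sum_Sh_S(j_S)=O(L)\quad\text{whenever }j_S\ge j_S^*\text{ for all }S.\tag{8}$$

To prove this, restrict $(\nu^*,\ell^*)$ to $S$ and add facilities to reach size $j_S$. We have $|y(S)-\ell^*(S)|\le x_S$ and $\ell^*(S)\le j_S$. So we can change the loads feasibly, by at most $x_S$ in total, to make them sum to $\min(y(S),j_S)$. Also, $(y(S)-j_S)^+\le x_S$.

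After using $f^*$ on the edges inside $S$, an imbalance of absolute mass at most $3x_S$ remains in $B(z_S,3r)$. Routing it through $z_S$ costs at most $9rx_S$. Now (7) and Lemma 7 give (8).

**The outer problem.** Form a metric space consisting of the outside vertices and one point for each cluster $S$, attached to $z_S$ by a pendant edge of length $3r$. Put $b_v=y_v$ at outside vertices, and $b_S=y(S)-n_S\in[-\frac12,\frac12]$. Define
$$F^*=\{v\text{ outside}:\nu_v^*>0\}\cup\{S:\nu^*(S)>n_S\}.$$
The loads $\ell_v^*$ and $\ell^*(S)-n_S$ are nonpositive off $F^*$. Mapping $f^*$ to the new space removes the edges inside clusters and lengthens each edge leaving a cluster by at most $12r$. By (1) and (7), $\kappa_b(F^*)=O(L)$.

Guess $q=|F^*|$ and $q'=\sum_S(\nu^*(S)-n_S-1)^+$. If $\nu^*(S)<n_S$, then $x_S\ge(n_S-\nu^*(S))/2$. Since $\nu^*\ge0$ at outside vertices,
$$\sum_Sn_S+q+q'\le\nu^*(V)+2\sum_Sx_S.\tag{9}$$

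Now make two independent computations.

1. Apply Lemma 6 with closing costs $\gamma_S=h_S(n_S)$, and $\gamma=0$ at outside vertices. Every $S\notin F^*$ has $j_S^*=n_S$. By (8), we obtain $F$ with $|F|=q$ and $\kappa_b(F)+\sum_{S\notin F}h_S(n_S)=O(L)$.
2. By dynamic programming, find integers $u_S\ge0$ with $\sum_S u_S\le q'$ that minimize $\sum_Sh_S(n_S+1+u_S)$. By (8), the minimum is $O(L)$.

**Assembly.** We may assume that points of $F$ serve their own demand in the outer solution.

- For $S\notin F$, use the inner plan of size $n_S$. It leaves demand $b_S^+$ at $z_S$ and has total slack $b_S^-$.
- For $S\in F$, use the inner plan of size $n_S+1+u_S$. It leaves no demand and has total slack at least $1/2$.
- Open one facility at each outside vertex of $F$.

Carry out the outer transport. Its cost does not increase, because the slack of $S$ lies within $3r$ of $z_S$.

Only points of $F$ can be overloaded. Each has spare capacity at least $1/2$ after serving the demand that comes from outer distance at most $r$. For a cluster this follows from its slack, and for an outside vertex from its not being rich.

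If such a point receives $x>1/2$ from farther away, add $\lceil x\rceil\le2x$ facilities there (at $z_S$ for a cluster). This adds at most $2\kappa_b(F)/r=O(L/R)$ facilities in total. The resulting plan costs $O(L)$. By (7) and (9), its size is at most $\nu^*(V)+O(L/R)$. ∎

## 6. Proofs of the main results

**Preprocessing.** Assume the instance is feasible and $k,U\le n$. If $n$ is below a suitable constant, use enumeration. A solution of cost zero, if one exists, is found by treating each set of co-located points separately.

Otherwise guess the longest assignment distance $\Lambda>0$ in an optimum. Regard all clients and facilities as distinct points, and replace the distance between distinct points $p,q$ by
$$\min\{n^3,\ 1+\lceil n\,d(p,q)/\Lambda\rceil\}.$$
This is a metric whose optimum is at most $3n\,\mathrm{OPT}/\Lambda\le3n^2$. For large $n$, a constant approximation uses no truncated distance, so this step loses a factor of at most 3.

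Multiply all distances by $n^2$, and subdivide the complete graph into unit edges. This gives a graph $G$ of polynomial size. Let $y$ put mass $1/U$ on each client. From now on $\mathrm{OPT}$ is measured in $G$ with these masses, so $\mathrm{OPT}\ge n^2$. Guess $L\in[2\,\mathrm{OPT},4\,\mathrm{OPT}]$.

**Choosing the radius.** The optimum, padded to size $k$, is a plan of cost at most $L/2$ and waste $W=k-n/U\le n-1$.

For the analysis, repeatedly choose a smallest ball that contains at least one unit of slack. Remove one unit of slack from that ball and decrease $\nu$ by one at its center. The $i$th operation reduces the waste by one and increases the cost by at most its radius $r_i$. The radii are nondecreasing.

Let $m$ be the largest index with $mr_m\le L/2$, or zero if there is none. Guess $m$, and put
$$R=\frac{L}{2(m+1)}\ge n.$$
After $m$ operations we have a plan of cost at most $L$ and waste $W-m$. Any next operation would have radius greater than $R$, so the slack $\omega$ of this plan is $(1,R)$-sparse. If $f^*$ is its optimal flow, then $y\equiv\partial f^*-\omega$.

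**Proof of Theorem 1.** Apply Theorem 9 to obtain an $(O(1),R/2)$-sparse vector $y'$. By transfer, $y'$ has a plan of waste $W-m$ and cost $O(L)$.

Apply Theorem 14 and transfer the result back to $y$. We obtain a plan of cost $O(L)$ and waste at most
$$W-m+O(L/R)=W-m+O(m+1).$$
If its waste exceeds $W$, apply Lemma 5, comparing with the plan of waste $W-m$. There $j=O(m+1)$, so the waste falls to $W$ and the cost stays $O(L)$.

The plan now has size at most $k$. Lemma 3 makes it nonnegative. Apply Lemma 4 with $N$ the set of all actual facilities, for which $c_y(N)\le\mathrm{OPT}$. This selects at most $k$ distinct facilities with fractional assignment cost $O(L)=O(\mathrm{OPT})$. By flow integrality, there is an integral assignment of no greater cost with at most $U$ clients per facility. ∎

**Proof of Corollary 2.** Ignore the bound $k$, and compute a constant approximation $N$ for hard-capacitated facility location [18]. Separately, ignore the opening costs, and compute $\nu$ by Theorem 1. Both problems are relaxations, so both solutions cost $O(\mathrm{OPT})$.

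Lemma 4 gives $N'\subseteq N$ with $|N'|\le k$ and assignment cost at most $c_y(N)+2c_y(\nu)$. Its opening cost is at most that of $N$. For exact loads, take $k=n/U$, which forces every open facility to be full. ∎
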